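# Uniqueness of the Davey–Stewartson ground state, and the branch of periodic solitons joining it to the line soliton

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the ground state of the elliptic–elliptic focusing Davey–Stewartson system is unique up to symmetries and nondegenerate whenever the symbol of the nonlinearity is nonnegative. The nonlocal coupling need not be small. The proof does not use radial symmetry and also covers anisotropic Hartree equations. When both nonlinear coefficients are positive, we then show that the local branch of periodic solitons found by Groves, Sun and Wahlén continues globally and converges to this ground state as the period tends to infinity.

## 1. Introduction and results

Consider the elliptic–elliptic focusing Davey–Stewartson (DS) system

$$iA_t+\Delta A+(\gamma_1|A|^2+\gamma_2\phi_x)A=0,\qquad \gamma_3\phi_{xx}+\phi_{yy}=\gamma_3(|A|^2)_x,$$

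with $\gamma_3>0$ and $\gamma_1+\gamma_2=2$. Standing waves $A=e^{it}u$ solve

$$-\Delta u+u=K(|u|^2)\,u, \tag{1}$$

where $K$ is the Fourier multiplier with symbol

$$m(\xi,\eta)=\gamma_1+\gamma_2\frac{\gamma_3\xi^2}{\gamma_3\xi^2+\eta^2}. \tag{2}$$

The equation that governs solitary water waves with weak surface tension has, after rescaling, $\gamma_1,\gamma_2>0$ [1].

A *ground state* is a nonzero $H^1$ solution of (1) that minimises

$$J(u)=\|u\|_{H^1}^4/N(u),\qquad N(u)=\int |u|^2K(|u|^2).$$

These are the nonzero solutions of least action.

### Previous results

DS ground states were constructed by Cipolatti [3] and by Papanicolaou, Sulem, Sulem and Wang [15]. Their mass is the threshold for blow-up and scattering [15, 18]. Uniqueness is recorded as open by Richards [17] and Rosenzweig [18, Remark 1.7].

For $\gamma_2=0$ uniqueness is Kwong's theorem [8]. For isotropic nonlocal equations there are the theorems of Lieb [11] and Lenzmann [9], and the recent results [2, 20]. All of these reduce the problem to radial functions, which is impossible for (2). For the related anisotropic polaron, Ricaud [16] proved uniqueness and nondegeneracy under weak anisotropy. I know of no nonperturbative uniqueness or nondegeneracy result for either problem.

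The DS equation also has the line soliton $u_*=\operatorname{sech}x$. For $\gamma_2>0$, Groves, Sun and Wahlén [7] showed that a local curve of $y$-periodic solitons bifurcates from it at a period $L_0=2\pi/\omega_0$. Dancer [5] had studied such solutions for local equations. Computations for related models, such as [12], suggest that these branches join line solitons to fully localised waves.

### New results

We study (1) on $\mathbb R^d$ under the following hypothesis.

**(H)** $d\in\{2,3\}$ and $0<\alpha\le2$. The symbol $m$ is measurable, even and homogeneous of degree $\alpha-d$, with $0<m(k)\le C|k|^{\alpha-d}$ almost everywhere.

Call a nonzero real $H^1$ solution *Fourier-positive* if $\hat u\ge0$. At a real solution $u$ put

$$V=K(u^2),\qquad \mathcal L_-=-\Delta+1-V,\qquad \mathcal L_+h=\mathcal L_-h-2uK(uh).$$

**Theorem 1.** *Assume (H).*

*(a) Equation (1) has exactly one Fourier-positive solution $Q$. It satisfies $Q>0$ and $\hat Q>0$, and it is invariant under every orthogonal map preserving $m$.*

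*(b) The ground states are exactly the functions $e^{i\theta}Q(\cdot-a)$, with $\theta\in\mathbb R$ and $a\in\mathbb R^d$.*

*(c) At $Q$ we have $\ker\mathcal L_-=\operatorname{span}\{Q\}$ and $\ker\mathcal L_+=\operatorname{span}\{\partial_1Q,\dots,\partial_dQ\}$.*

With $d=\alpha=2$ this covers DS for all $\gamma_1\ge0$ and $\gamma_3>0$. With $d=3$ and $\alpha=1$ it covers the anisotropic polaron, $m(k)=|k|^{-2}-(k\cdot\varepsilon k)^{-1}$, for every dielectric matrix $\varepsilon>I$. By scaling, it classifies all optimisers of the inequality $N(u)\le C\|\nabla u\|_2^\alpha\|u\|_2^{4-\alpha}$.

Now let $\Sigma_L=\mathbb R\times(\mathbb R/L\mathbb Z)$. Let $X$ be the space of real $H^1(\Sigma_L)$ functions that are even in both $x$ and $y$. We identify these spaces for different $L$ by rescaling $y$. Let $\mathcal S\subset X\times(0,\infty)$ be the set of pairs $(u,L)$ such that $u$ solves (1)–(2) on $\Sigma_L$ and $\hat u>0$ almost everywhere.

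**Theorem 2.** *Let $\gamma_1,\gamma_2,\gamma_3>0$. The members of $\mathcal S$ are positive, smooth and uniformly bounded. They decay exponentially in $x$ and have minimal period $L$ in $y$. Moreover:*

*(a) There is a connected set $\mathcal C\subset\mathcal S$ with closure $\mathcal C\cup\{(u_*,L_0)\}$. Near $(u_*,L_0)$ it is one half of the curve of [7].*

*(b) $\mathcal C$ contains a solution of every period $L>L_0$.*

*(c) For all large $L$, the set $\mathcal S$ has exactly one member $u_L$ of period $L$, and*

$$\|u_L-Q\|_{H^1(\mathbb R\times(-L/2,L/2))}\to0\qquad(L\to\infty).$$

The method needs $m\ge0$, so it leaves the case $\gamma_1<0$ open. I also make no claim about solutions that are merely pointwise positive.

### Method

We order potentials by their Fourier transforms. A correlation inequality of Ginibre type [6], developed for Schrödinger operators by Miyao [13], says that the *normalised* ground-state density is monotone in this order. We use it as a maximum principle for (1), and run a sliding argument in the spirit of Berestycki and Nirenberg, with dilations in Fourier space. The reduction to Fourier-positive solutions uses the Fourier rearrangement of Lenzmann and Sok [10].

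## 2. Preliminaries

We normalise the Fourier transform by $f=\int\hat f(k)e^{ik\cdot x}dk$, so that $\widehat{fg}=\hat f*\hat g$. For real $f,g$ put $D(f,g)=\int fKg$ and $D(f)=D(f,f)$. The Hardy–Littlewood–Sobolev inequality, or Plancherel's theorem when $\alpha=d$, gives

$$0\le D(f)\le C\|f\|_p^2,\qquad p=\frac{2d}{2d-\alpha}\in(1,2]. \tag{3}$$

For fixed $u\in H^1$, the map $h\mapsto uh$ is compact from $H^1$ to $L^p$, by Rellich's theorem.

**Existence.** Take a minimising sequence for $J$ with $\|u_n\|_{H^1}=1$. By (3) and Lions' vanishing lemma, after translations a subsequence has a weak limit $u\ne0$. Put $r_n=u_n-u$. Then $ur_n\to0$ and $|r_n|^2\rightharpoonup0$ in $L^p$, so $N(u_n)=N(u)+N(r_n)+o(1)$.

With $c=\|u\|_{H^1}^2$ this gives $1\le c^2+(1-c)^2$. Hence $c=1$ and $u$ is a minimiser. A minimiser normalised by $\|u\|_{H^1}^2=N(u)$ solves (1). Every nonzero solution has $J(u)=\|u\|_{H^1}^2$.

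**Regularity.** Let $u\in H^1$ solve (1), and put $V=K(|u|^2)$. Then $\hat V\in L^1+L^2$, so $V\in L^\infty+L^2$ and $u\in H^2$. Iteration gives $u\in H^s$ for all $s$ and $\hat V\in L^1$.

Thus $V$ is continuous and tends to zero at infinity. It follows that $u$ and its derivatives decay exponentially. In particular, $\hat u$ and $\widehat{|u|^2}$ are real-analytic. In the same way, any $h\in\ker\mathcal L_+$ lies in $H^2$, satisfies $m\,\widehat{uh}\in L^1$, and decays exponentially.

We use the following standard fact. If $V$ is continuous and tends to zero, and $\inf\sigma(-\Delta-V)<0$, then this infimum is a simple isolated eigenvalue with a positive eigenfunction. We call that eigenfunction, normalised in $L^2$, the *principal eigenfunction* of $V$.

**Lemma 3.** *A Fourier-positive solution $u$ satisfies $\hat u>0$ everywhere and is a positive multiple of the principal eigenfunction of $V$.*

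*Proof.* By analyticity $\hat u>0$ almost everywhere. So $\hat V=m\,(\hat u*\hat u)>0$ almost everywhere, and $(1+|k|^2)\hat u=\hat V*\hat u>0$ everywhere.

Let $\psi$ be the principal eigenfunction. Replacing $\hat\psi$ by $|\hat\psi|$ preserves the $L^2$ norm and does not increase $\int(|\nabla\psi|^2-V\psi^2)$. By simplicity, $\hat\psi\ge0$. Hence $\langle u,\psi\rangle>0$, and the eigenfunction $u$ is a positive multiple of $\psi$. ∎

**Lemma 4.** *Every ground state has the form $e^{i\theta}u(\cdot-a)$ with $u$ a Fourier-positive ground state.*

*Proof.* Let $v$ be a ground state. Since $J(|v|)\le J(v)$, the function $|v|$ is also a ground state, with the same potential. Being nonnegative, it is a multiple of the principal eigenfunction. So $v=e^{i\theta}|v|$, and we may assume $v>0$.

Define $u$ by $\hat u=|\hat v|$. It has the same $H^1$ norm as $v$, and $|\hat v*\hat v|\le\hat u*\hat u$. Therefore $u$ is a ground state and $N(u)=N(v)$. Since $m>0$ almost everywhere, continuity gives $|\hat v*\hat v|=\hat u*\hat u$ everywhere.

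By Lemma 3, $\chi=\hat v/\hat u$ is continuous and unimodular, with $\chi(0)=1$. Equality in the triangle inequality shows that $\chi(l)\chi(k-l)$ does not depend on $l$, so it equals $\chi(k)$. Thus $\chi(k)=e^{-ia\cdot k}$ for some $a$. ∎

## 3. The comparison principle

The next lemma is a form of the Ginibre–Miyao inequality. We include a proof.

**Lemma 5.** *Let $V_1,V_2$ be real potentials with $0\le\hat V_1\le\hat V_2\in L^1$, having principal eigenfunctions $\psi_1,\psi_2$. Then $\widehat{\psi_1^2}\le\widehat{\psi_2^2}$.*

*Proof.* The potentials and their principal eigenfunctions are even. The function $\Gamma(s,t)=\psi_2(s-t)\psi_1(s+t)$ spans the lowest eigenspace of

$$H=-\tfrac12(\Delta_s+\Delta_t)-U,\qquad U(s,t)=V_2(s-t)+V_1(s+t),$$

on $L^2(\mathbb R^{2d})$. Let $E$ be its eigenvalue.

Identify real functions in $L^2(\mathbb R^{2d})$ with Hilbert–Schmidt operators on $L^2(\mathbb R^d)$. Let $\mathcal K$ be the closed convex cone of symmetric positive semidefinite ones. Let $C_k$ and $S_k$ denote multiplication by $\cos(k\cdot s)$ and $\sin(k\cdot s)$. By the addition formula for the cosine, multiplication by $U$ acts as

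$$G\mapsto\int\Big[(\hat V_2+\hat V_1)(k)\,C_kGC_k+(\hat V_2-\hat V_1)(k)\,S_kGS_k\Big]dk.$$

This map preserves $\mathcal K$, and hence so does multiplication by $e^{\tau U}$ for $\tau\ge0$. The free semigroup acts as $G\mapsto e^{\tau\Delta/2}Ge^{\tau\Delta/2}$, which also preserves $\mathcal K$. By Trotter's formula, $e^{-\tau H}$ preserves $\mathcal K$.

Take a positive $f\in L^2(\mathbb R^d)$. As $\tau\to\infty$, $e^{-\tau(H-E)}(f\otimes f)$ converges to a positive multiple of $\Gamma$. Thus $\Gamma\in\mathcal K$. Since both $\psi_j$ are normalised,

$$\begin{aligned}\int(\psi_2^2-\psi_1^2)\cos(k\cdot x)\,dx&=2^d\iint\Gamma^2\,[\cos k\cdot(s-t)-\cos k\cdot(s+t)]\,ds\,dt\\&=2^{d+1}\operatorname{tr}(\Gamma\,S_k\Gamma S_k)\ge0.\qquad∎\end{aligned}$$

Let $\mathcal V$ be the Hilbert space of real potentials with norm given by

$$\|W\|_{\mathcal V}^2=(2\pi)^d\int|\hat W|^2/m.$$

It satisfies

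$$(W,Kf)_{\mathcal V}=\int Wf,\qquad\Big|\int Wf\Big|\le\|W\|_{\mathcal V}D(f)^{1/2}\le C\|W\|_{\mathcal V}\|f\|_p. \tag{4}$$

By duality, $W\mapsto Wu$ is compact from $\mathcal V$ to $H^{-1}$ for each $u\in H^1$.

We shall also use a consequence of dominated convergence. A bounded sequence in a weighted $L^2$ space tends weakly to zero if it is supported on sets whose indicator functions tend to zero almost everywhere.

## 4. Uniqueness

Let $u_1,u_2$ be Fourier-positive solutions with masses $M_j=\|u_j\|_2^2$, labelled so that $M_1\le M_2$. Put

$$\psi_j=u_j/\sqrt{M_j},\qquad r_j=\widehat{\psi_j^2}>0,\qquad V_j=K(u_j^2).$$

Thus $\hat V_j=M_j\,m\,r_j$.

For $0<t\le1$, the potential $V^t(x)=t^2V_1(tx)$ has principal eigenfunction $t^{d/2}\psi_1(tx)$, with eigenvalue $-t^2$. The square of this eigenfunction has Fourier transform $r^t(k)=r_1(k/t)$. Homogeneity of $m$ and $\alpha\le2$ give

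$$\hat V^t=t^{2-\alpha}M_1\,m\,r^t\le M_2\,m\,r^t,\qquad\|V^t\|_{\mathcal V}=t^{2-\alpha/2}\|V_1\|_{\mathcal V}. \tag{5}$$

Define $W_t$ by $\hat W_t=(\hat V^t-\hat V_2)_+$. It depends continuously on $t$ in $\mathcal V$. By (5), $\hat W_t$ vanishes wherever $r^t\le r_2$. Our aim is to show that $W_1=0$.

**Lemma 6.** *There is no sequence $t_n\in(0,1]$ such that $W_{t_n}\ne0$, $\|W_{t_n}\|_{\mathcal V}\to0$, and $\limsup_n r^{t_n}<r_2$ almost everywhere.*

*Proof.* Suppose there is one. Write $W=W_{t_n}$ and $\epsilon_n=\|W\|_{\mathcal V}$. The last hypothesis implies $W/\epsilon_n\rightharpoonup0$ in $\mathcal V$. By compactness,

$$\|W\psi_2\|_{H^{-1}}=o(\epsilon_n).$$

Since $\int W\psi_2^2\ge0$, the potential $V_2+W$ has a principal eigenfunction $\varphi_n$, with eigenvalue at most $-1$. Write

$$\varphi_n=c_n\psi_2+h_n,\qquad h_n\perp\psi_2,\qquad c_n=(1-\|h_n\|_2^2)^{1/2}.$$

Pair the eigenvalue equation with $h_n$. The spectral gap of $-\Delta-V_2$ and (4) give

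$$\begin{aligned}c\|h_n\|_{H^1}^2\le\langle(-\Delta+1-V_2)h_n,h_n\rangle&\le c_n\int W\psi_2h_n+\int Wh_n^2\\&\le o(\epsilon_n)\|h_n\|_{H^1}+C\epsilon_n\|h_n\|_{H^1}^2.\end{aligned}$$

Hence $\|h_n\|_{H^1}=o(\epsilon_n)$, and so $\|\varphi_n^2-\psi_2^2\|_p=o(\epsilon_n)$.

On the other hand $\hat V^{t_n}\le\hat V_2+\hat W$, so Lemma 5 gives $r^{t_n}\le\widehat{\varphi_n^2}$. By (5), on the set where $\hat W>0$,

$$\hat W\le M_2\,m\,\big(\widehat{\varphi_n^2}-r_2\big).$$

Multiply by $(2\pi)^d\hat W/m$ and integrate. This gives

$$\epsilon_n^2\le M_2\int W(\varphi_n^2-\psi_2^2)=o(\epsilon_n^2),$$

a contradiction. ∎

**Proof of Theorem 1(a) and (b).** As $t\to0$ we have $\|W_t\|_{\mathcal V}\le\|V^t\|_{\mathcal V}\to0$. Also $r^t(k)\to0<r_2(k)$ for $k\ne0$. By Lemma 6, $W_t=0$ for small $t$. Let $t_*$ be the largest $t\le1$ with $W_t=0$.

Suppose $t_*<1$. Lemma 5 gives $r^{t_*}\le r_2$. If these two functions were identical, $V^{t_*}$ and $V_2$ would have the same principal eigenfunction. Then $V^{t_*}-t_*^2=V_2-1$, which is false at infinity. Both functions are analytic, so $r^{t_*}<r_2$ almost everywhere. A sequence $t_n\downarrow t_*$ now contradicts Lemma 6.

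Thus $t_*=1$, that is, $\hat V_1\le\hat V_2$. The equations for $u_1$ and $u_2$ give

$$0=\int(V_2-V_1)u_1u_2=(2\pi)^d\int(\hat V_2-\hat V_1)\,(\hat u_1*\hat u_2).$$

Since $\hat u_1*\hat u_2>0$, we get $V_1=V_2$. Hence $u_1^2=u_2^2$, and $u_1=u_2$ by positivity.

Existence of $Q$ and part (b) follow from Lemma 4. The invariance of $Q$ follows from uniqueness. ∎

## 5. Nondegeneracy

Lemma 3 gives $\ker\mathcal L_-=\operatorname{span}\{Q\}$. The operator $\mathcal L_+$ commutes with $x\mapsto-x$, so we treat odd and even real functions separately.

### Odd functions

Let $u$ be a real solution with $\hat u>0$ almost everywhere. On the set $k_1+k_2+k_3+k_4=0$ define the measure

$$d\mu=(2\pi)^d\,m(k_1+k_2)\prod_{j=1}^4\hat u(k_j)\,dk_1dk_2dk_3.$$

It is invariant under the exchanges $1\leftrightarrow2$, $3\leftrightarrow4$ and $(1,2)\leftrightarrow(3,4)$. By (1), each marginal has density $(2\pi)^d(1+|k|^2)\hat u^2$.

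For real odd $h\in H^1$, write $\hat h=i\hat ug$ with $g$ real and odd. Put $g_j=g(k_j)$. Then

$$\|h\|_{H^1}^2=\int g_1^2\,d\mu,\qquad D(u^2,h^2)=-\int g_1g_2\,d\mu,\qquad D(uh)=-\int g_1g_3\,d\mu.$$

By the symmetries of $\mu$,

$$\langle\mathcal L_+h,h\rangle=\frac14\int(g_1+g_2+g_3+g_4)^2\,d\mu\ge0. \tag{6}$$

Now let $u=Q$ and $\mathcal L_+h=0$. Then $g$ is continuous, so (6) gives $\sum g(k_j)=0$ whenever $\sum k_j=0$. Taking $k_4=0$ shows that $g$ is additive, hence linear. Thus $h=a\cdot\nabla Q$ for some $a$. Conversely, these functions lie in the kernel by translation invariance.

### Even functions

Put $Y=x\cdot\nabla Q+\frac{d+2-\alpha}2Q$. Equation (1) and its scaling law give

$$\mathcal L_+Q=-2VQ,\qquad\mathcal L_+Y=-2Q. \tag{7}$$

In particular $\langle Y,VQ\rangle=\|Q\|_2^2\neq0$ and $\langle\mathcal L_+Y,Y\rangle=-(2-\alpha)\|Q\|_2^2\le0$.

Since $Q$ minimises $J$, the form of $\mathcal L_+$ is nonnegative on $\{VQ\}^\perp$. Given $f\perp Q$, choose $c$ with $f+cY\perp VQ$. Then (7) gives

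$$0\le\langle\mathcal L_+(f+cY),f+cY\rangle\le\langle\mathcal L_+f,f\rangle.$$

In other words,

$$2D(Qf)\le\langle\mathcal L_-f,f\rangle\qquad\text{for }f\perp Q. \tag{8}$$

Let $\mathcal R$ be the inverse of $\mathcal L_-$ on $\{Q\}^\perp$, extended by $\mathcal RQ=0$. Define an operator on $\mathcal V$ by

$$TW=2K\big(Q\,\mathcal R(QW)\big).$$

It is symmetric, since $(TW,W')_{\mathcal V}=2\langle\mathcal R(QW),QW'\rangle$. It has two further properties.

*First, $0\le T\le1$.* With $f=\mathcal R(QW)$, (4) and (8) give

$$\langle\mathcal L_-f,f\rangle=\int WQf\le\|W\|_{\mathcal V}\big(\tfrac12\langle\mathcal L_-f,f\rangle\big)^{1/2}.$$

So $(TW,W)_{\mathcal V}=2\langle\mathcal L_-f,f\rangle$ lies between $0$ and $\|W\|_{\mathcal V}^2$.

*Second, if $0\le\hat W\in L^1$ then $\widehat{TW}\ge0$.* Let $\psi_\epsilon$ be the principal eigenfunction of $V+\epsilon W$. First-order perturbation theory gives, in $L^1$,

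$$\partial_\epsilon\psi_\epsilon^2\big|_{\epsilon=0}=2\|Q\|_2^{-2}\,Q\,\mathcal R(QW).$$

By Lemma 5 this function has nonnegative Fourier transform.

Now let $h\in\ker\mathcal L_+$ be even, and put $W=2K(Qh)$. By (7), $h\perp Q$ and $\int WQ^2=2\langle h,VQ\rangle=0$. The equation for $h$ reads $h=\mathcal R(QW)$, so $TW=W$.

The function $\hat W$ is real and integrable. Define $W^\pm$ by $\widehat{W^\pm}=(\hat W)_\pm$. The two properties of $T$ give

$$\|W^+\|_{\mathcal V}^2=(TW^+,W^+)_{\mathcal V}-(TW^-,W^+)_{\mathcal V}\le(TW^+,W^+)_{\mathcal V}\le\|W^+\|_{\mathcal V}^2.$$

Hence $TW^+=W^+$, and then $TW^-=W^-$.

It follows that $\widehat{W^\pm}/m$ are the Fourier transforms of $2Q\,\mathcal R(QW^\pm)$. These transforms are analytic, because $Q$ decays exponentially. Their product is zero, so one of them vanishes identically.

Thus $\hat W$ has one sign. Since $\int WQ^2=0$ and $\widehat{Q^2}>0$, we conclude that $W=0$ and $h=0$. This completes the proof of Theorem 1. ∎

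## 6. The global branch

From now on $m$ is given by (2) with $\gamma_1,\gamma_2>0$, so that $\gamma_1\le m\le2$. Write $z=(x,y)$, $\omega=2\pi/L$ and

$$u=\sum_{j\in\mathbb Z}\int\hat u(\xi,j)e^{i\xi x+ij\omega y}\,d\xi.$$

The operator $K=K_L$ has symbol $m(\xi,j\omega)$, and it depends smoothly on $L$ in operator norm. Define

$$F:X\times(0,\infty)\to X^*,\qquad F(u,L)=-\Delta u+u-K_L(u^2)u.$$

This map is smooth. Its derivative $\partial_uF=\mathcal L_+$ is a compact perturbation of $-\Delta+1$, so $F$ is Fredholm of index one. Put $Z=F^{-1}(0)$.

As in Section 2, solutions are smooth and decay exponentially in $x$. So each $\hat u(\cdot,j)$ is analytic. For a solution with $\hat u\ge0$, put

$$\Lambda(u)=\{j:\hat u(\cdot,j)\not\equiv0\}.$$

This set is symmetric, and (1) gives $\Lambda+\Lambda+\Lambda\subset\Lambda$. If $0\in\Lambda$, it is therefore a subgroup of $\mathbb Z$. If $0,1\in\Lambda$, then $(u,L)\in\mathcal S$.

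A member of $\mathcal S$ has minimal period $L$, and it is positive by the proof of Lemma 3. The computation (6) applies on the cylinder and gives, on $\mathcal S$,

$$\langle\mathcal L_+h,h\rangle\ge0\quad\text{for all real }h\in H^1(\Sigma_L)\text{ with }h(-z)=-h(z). \tag{9}$$

### 6.1 A priori bounds

Let $\varrho(z)$ be the distance in $\Sigma_L$ from $z$ to the set $\{(0,0),(0,L/2)\}$.

**Lemma 7.** *There is a constant $C$ such that every $(u,L)\in\mathcal S$ satisfies*

$$2^{-1/2}\le u(0)=\|u\|_\infty\le C,\qquad\|V\|_\infty+\|u\|_{H^1(\Sigma_L)}+L^{-1}\le C,$$

$$\int_{\varrho>R}u^4\le CR^{-2}\qquad(R>0). \tag{10}$$

*Proof.* Put $b=u(0)$. Fourier positivity gives $b=\|u\|_\infty$ and $\|V\|_\infty=V(0)\le2b^2$. It also gives

$$0\le-\Delta u(0)=(V(0)-1)b\le2b^3.$$

Hence $2b^2\ge1$. Using $\cos\theta\ge1-\theta^2/2$ in the Fourier representation of $u$, we get $u(z)\ge b-b^3|z|^2$. Regarding $u$ as a periodic function on $\mathbb R^2$, we obtain

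$$\int_{|z|<1/(2b)}u^2\ge\tfrac14.$$

Since $u$ is a positive solution, $-\Delta+1-V\ge0$ on $\mathbb R^2$. For real $\zeta\in H^1(\mathbb R^2)$ define $\zeta^\#$ by $\widehat{\zeta^\#}=|\hat\zeta|$. Fourier positivity and $m\ge\gamma_1$ give

$$\gamma_1\int_{\mathbb R^2} u^2\zeta^2\le\int_{\mathbb R^2} V(\zeta^\#)^2\le\|\zeta\|_{H^1(\mathbb R^2)}^2.$$

So the disc of radius $1/(2b)$ has $H^1$ capacity at least $\gamma_1/4$. The capacity of a disc in the plane tends to zero with its radius. Hence $b\le C$.

Next let $g$ be odd, bounded and Lipschitz on $\Sigma_L$. Use $h=ug|g|$ in (9), together with the identity $\langle\mathcal L_-(uf),uf\rangle=\int u^2|\nabla f|^2$. This gives

$$\gamma_1\int u^4g^4\le2\int u^2g^2|\nabla g|^2.$$

By Cauchy–Schwarz, $\int u^4g^4\le C\int|\nabla g|^4$.

Take for $g$ the two components of $G/(R^2+|G|^2)^{1/2}$, where $G=(x,\omega^{-1}\sin\omega y)$. Since $|G|\ge2\varrho/\pi$ and $|\nabla G|\le\sqrt2$,

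$$\int_{\varrho>R}u^4\le C\int_{\Sigma_L}(R^2+\varrho^2)^{-2}\le CR^{-2}.$$

This is (10). With the bound on $b$, it gives $\|u\|_{H^1}^2=D(u^2)\le2\int u^4\le C$.

Finally, $h=u_y$ is nonzero, has no mode $j=0$, and solves $\mathcal L_+h=0$. Therefore $\omega^2\|h\|_2^2\le\|h\|_{H^1}^2\le6b^2\|h\|_2^2$, which bounds $L^{-1}$. ∎

By Lemma 7, a sequence in $\mathcal S$ with bounded periods has a subsequence that converges in $L^4$. By the equation it then converges in $H^1$. Hence $\overline{\mathcal S}\cap\{L\le L_1\}$ is compact for every $L_1$.

### 6.2 The local curve

At $u_*$, the operator $\mathcal L_+$ acts on the mode $\cos\eta y$ as

$$\ell_\eta=-\partial_x^2+1+\eta^2-2u_*^2-2u_*\,m(-i\partial_x,\eta)\,u_*,$$

on even functions of $x$. On this space $\ell_0=-\partial_x^2+1-6\operatorname{sech}^2x$ has spectrum $\{-3\}\cup[1,\infty)$, and $-3$ is simple.

The family $\ell_\eta-\eta^2$ is nondecreasing in $\eta\ge0$. Its bounded part is norm continuous for $\eta>0$ and strongly continuous at $0$. So $\ell_\eta$ has at most one eigenvalue below $1$. The bottom of its spectrum increases strictly and continuously from $-3$ to $\infty$.

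This bottom vanishes at a single value $\eta=\omega_0$. It is the frequency of [7], as one sees by eliminating $\phi$ from the eigenvalue problem there. The rearrangement argument of Lemma 3 lets us choose the null function $e$ with $\hat e\ge0$. Its equation then gives $\hat e>0$.

Put $P_0=(u_*,L_0)$. The kernel of $\partial_uF(P_0)$ is spanned by $e(x)\cos\omega_0y$. The transversality condition holds because $\partial_\eta\langle\ell_\eta e,e\rangle\ge2\eta\|e\|_2^2>0$.

By the Crandall–Rabinowitz theorem [4], near $P_0$ the set $Z$ consists of the line $\{(u_*,L)\}$ and a smooth curve

$$P(s)=(u_s,L(s)),\qquad u_s=u_*+s\,e(x)\cos\omega y+O(s^2).$$

We take as parameter the linear coordinate $s=s(u)$ that is the appropriate positive multiple of $\int\hat e(\xi)\hat u(\xi,1)\,d\xi$. By local uniqueness, this is the curve of [7].

We need one more fact from the proof of that theorem. For $v$ with $s(v)=0$, the map

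$$(v,L)\mapsto s^{-1}F\big(u_*+s(e\cos\omega y+v),L\big)$$

extends smoothly to $s=0$, where its derivative at $(0,L_0)$ is invertible. Hence, for small $\delta>0$,

$$F|_{\{s=\delta\}}\text{ is a local diffeomorphism at }P(\delta). \tag{11}$$

### 6.3 Fourier positivity persists

**Lemma 8.** *The set $\mathcal S$ is open in $Z$. For small $|s|$, we have $P(s)\in\mathcal S$ if and only if $s>0$.*

*Proof.* Suppose that $(u_n,L_n)\to(u,L)$ in $Z$, that $\hat u\ge0$, and that no $\hat u_n$ is nonnegative. Define $w_n\ne0$ and $a_n$ by $\hat w_n=(\hat u_n)_-$ and $\hat a_n=|\hat u_n|$. Then $a_n\to u$ in $H^1$.

Pair the equation for $u_n$ with $-w_n$. In Fourier variables, use the elementary inequality

$$-t_1t_2t_3\le(t_1)_-|t_2t_3|+(t_2)_-|t_1t_3|+(t_3)_-|t_1t_2|.$$

The result is

$$\|w_n\|_{H^1}^2\le D(a_n^2,w_n^2)+2D(a_nw_n).$$

Let $w\in X$ be a weak subsequential limit of $w_n/\|w_n\|_{H^1}$. Compactness gives $1\le D(u^2,w^2)+2D(uw)$, so

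$$w\ne0,\qquad\langle\mathcal L_+w,w\rangle\le0. \tag{12}$$

Moreover, $\hat w$ vanishes at almost every frequency at which $\hat u_n\ge0$ for all large $n$.

Suppose first that $(u,L)\in\mathcal S$. We may assume that $\hat u_n\to\hat u>0$ almost everywhere. Then $w=0$, contradicting (12). So all solutions near $(u,L)$ have nonnegative Fourier transform. They also have $0,1\in\Lambda$, so they belong to $\mathcal S$.

Suppose next that $(u_n,L_n)=P(s_n)$ with $s_n\downarrow0$. We may assume that, almost everywhere,

$$\hat u_n(\cdot,0)\to\hat u_*>0,\qquad s_n^{-1}\hat u_n(\cdot,\pm1)\to\hat e/2>0.$$

Then $w$ contains only modes $|j|\ge2$. On these modes $\ell_{|j|\omega_0}$ is positive definite, which again contradicts (12). Hence $\hat u_s\ge0$ and $P(s)\in\mathcal S$ for small $s>0$.

Conversely, the coordinate $s(u)$ is positive on $\mathcal S$. ∎

**Lemma 9.** $\overline{\mathcal S}=\mathcal S\cup\{P_0\}$.

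*Proof.* Let $(u,L)\in\overline{\mathcal S}$. Then $u\ge0$, $\hat u\ge0$, and (9) holds. Also $u\ne0$, because solutions satisfy $\|u\|_{H^1}^2\le C\|u\|_{H^1}^4$. Therefore $\Lambda(u)=q\mathbb Z$ for some integer $q\ge0$. If $q=1$, then $(u,L)\in\mathcal S$.

If $q=0$, then $u$ is an even nonnegative solution of $-u''+u=2u^3$, so $u=u_*$. Testing (9) with $f(x)\sin\omega y$, for even $f$, gives $\omega\ge\omega_0$. If $\omega>\omega_0$, then $\partial_uF$ is invertible, and the only nearby solutions are line solitons. Hence $(u,L)=P_0$.

It remains to exclude $q\ge2$. Consider the local quadratic form

$$B(h,\theta)=\int_{\Sigma_L}\Big[|\nabla h|^2+(1-V-2\gamma_1u^2)h^2-2\gamma_2uh\theta_x+\frac{\gamma_2}2\big(\theta_x^2+\gamma_3^{-1}\theta_y^2\big)\Big].$$

Completing the square in Fourier variables gives $B(h,\theta)\ge\langle\mathcal L_+h,h\rangle$. By (9), $B\ge0$ on pairs of $H^1$ functions with $h$ odd and $\theta$ even under $z\mapsto-z$.

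Let $\phi$ be the mean flow of $u$, chosen odd in $x$. Differentiating the DS system in $y$ shows that $(u_y,\phi_y)\in H^1\times H^1$ solves the Euler–Lagrange system of $B$. Both functions are odd and $L/q$-periodic in $y$, so they vanish on $y=\pm L/(2q)$. Put

$$(h,\theta)=(u_y,\phi_y)\,\mathbf 1_{\{|y|<L/(2q)\}}.$$

This pair lies in $H^1\times H^1$ and has the required parities. Integration by parts gives $B(h,\theta)=0$, so it minimises $B$ in its parity class.

The form $B$ does not couple this class to the opposite one. So $(h,\theta)$ solves the Euler–Lagrange system on the whole cylinder, and it is smooth by elliptic regularity. Since $q\ge2$, it vanishes on an open strip adjacent to $y=L/(2q)$. Thus $u_y$ vanishes to infinite order on that line.

But $(u,\phi)$ is a smooth solution of an analytic elliptic system, so it is real-analytic [14]. Hence $u_y\equiv0$, contradicting $q\ne0$. ∎

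### 6.4 The periods are unbounded

Let $\overline{\mathcal C}$ be the connected component of $P_0$ in $\overline{\mathcal S}$, and put $\mathcal C=\overline{\mathcal C}\setminus\{P_0\}$. By Lemmas 8 and 9, a neighbourhood of $P_0$ in $\overline{\mathcal S}$ is an arc with endpoint $P_0$. So $\mathcal C$ is connected, and Theorem 2(a) follows.

Suppose that $L$ is bounded on $\mathcal C$. Then $\overline{\mathcal C}$ is a compact component of the locally compact space $\overline{\mathcal S}$. By the Šura-Bura theorem, it lies in a compact, relatively open set $Z_1\subset\overline{\mathcal S}$.

Fix a small $\delta>0$ and put $Z_2=Z_1\setminus P([0,\delta))$. This set is compact. By Lemma 8, $Z_2\setminus\{P(\delta)\}$ is open in $Z$.

Take a small ball $\mathcal B$ about $P(\delta)$. Cover $Z_2\setminus\mathcal B$ by finitely many balls whose closures meet $Z$ only in $Z_2\setminus\{P(\delta)\}$. Fredholm maps are locally proper, so we may assume that $F$ is proper on the closures of all these balls, including $\mathcal B$.

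Let $\mathcal O$ be the union of the covering balls and $\mathcal B\cap\{s>\delta\}$. Then:

- $F$ is proper on $\overline{\mathcal O}$;
- $Z\cap\partial\mathcal O=\{P(\delta)\}$;
- near $P(\delta)$, the set $\mathcal O$ is the half-space $\{s>\delta\}$.

By the Sard–Smale theorem [19], $F$ has regular values $f$ arbitrarily close to $0$. For small $f$, properness shows that $F^{-1}(f)$ meets $\partial\mathcal O$ only near $P(\delta)$. By (11) it does so exactly once, and transversally.

Thus $F^{-1}(f)\cap\overline{\mathcal O}$ is a compact one-dimensional manifold with exactly one boundary point. This is impossible. So $L$ is unbounded on $\mathcal C$, and connectedness gives Theorem 2(b).

### 6.5 The limit of large period

Let $\Omega_L=\mathbb R\times(-L/2,L/2)$. Regard $K_L$ as a self-adjoint operator on $L^2(\mathbb R^2)$, by restricting to $\Omega_L$ and extending by zero. Its norm is at most $2$.

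For $f,g\in C_c^\infty$ and large $L$, the quantity $\langle K_Lf,g\rangle$ is a Riemann sum of the continuous, rapidly decreasing function

$$\eta\mapsto(2\pi)^2\int m\,\hat f\,\overline{\hat g}\,d\xi.$$

So it tends to $\langle Kf,g\rangle$. The same argument with $m^2$ gives $\|K_Lf\|_2\to\|Kf\|_2$. Hence $K_L\to K$ strongly. By self-adjointness, if $L_n\to\infty$ then

$$f_n\rightharpoonup f\text{ in }L^2\quad\Longrightarrow\quad K_{L_n}f_n\rightharpoonup Kf. \tag{13}$$

Let $(u_n,L_n)\in\mathcal S$ with $L_n\to\infty$, and put $\tilde u_n(x,y)=u_n(x,y+L_n/2)$. By Lemma 7 and elliptic estimates, along a subsequence

$$u_n\to v,\qquad\tilde u_n\to\tilde v\qquad\text{in }C^1_{\rm loc}(\mathbb R^2).$$

The limits are even, nonnegative and in $H^1(\mathbb R^2)$. By (13) they solve (1). Also $v(0)\ge2^{-1/2}$.

The functions $u_n\pm\tilde u_n$ are positive definite, so their limits $v\pm\tilde v$ are too. By Bochner's theorem, $|\hat{\tilde v}|\le\hat v$. Theorem 1(a) now gives $v=Q$. Since $\|\tilde v\|_{H^1}\le\|Q\|_{H^1}$, the function $\tilde v$ is zero or a ground state. By Theorem 1(b), $\tilde v\in\{0,Q\}$.

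**Claim.** *Let $u_n'\in X$ be solutions of period $L_n$ that satisfy the upper bounds of Lemma 7, including (10), and have the same pair of limits $(v,\tilde v)$. Then $u_n'=u_n$ for large $n$.*

Suppose not. Along a subsequence put $h_n=(u_n-u_n')/\|u_n-u_n'\|_{H^1}$. Then

$$(-\Delta+1)h_n=K_{L_n}(u_n^2)h_n+u_n'K_{L_n}\big((u_n+u_n')h_n\big).$$

Consider a local weak limit of $h_n$ about either of the points $(0,0)$ and $(0,L_n/2)$. By (13), it is an even $H^1$ solution of the equation linearised at $Q$ or at $0$. By Theorem 1(c), or by invertibility of $-\Delta+1$, it vanishes.

So $h_n\to0$ in $L^4(\{\varrho<R\})$ for every $R$. With (10) this gives

$$\|u_nh_n\|_2+\|u_n'h_n\|_2\to0.$$

By (13), $K_{L_n}(h_n^2)$ tends weakly to zero about both points. Using (10) and the local convergence of $u_n$, we get $D(u_n^2,h_n^2)\to0$. Pairing the equation with $h_n$ now gives

$$1=D(u_n^2,h_n^2)+D\big(u_n'h_n,(u_n+u_n')h_n\big)\to0.$$

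This contradiction proves the claim.

If $\tilde v=Q$, the claim applies with $u_n'=\tilde u_n$. Then $u_n$ has period $L_n/2$, which is impossible in $\mathcal S$. Hence $\tilde v=0$.

By (10), $u_n\mathbf 1_{\Omega_{L_n}}\to Q$ in $L^4$. Therefore

$$\|u_n\|_{H^1(\Omega_{L_n})}^2=\langle K_{L_n}(u_n^2),u_n^2\rangle\to N(Q)=\|Q\|_{H^1}^2.$$

Together with local convergence, this gives $\|u_n-Q\|_{H^1(\Omega_{L_n})}\to0$.

The sequence was arbitrary, so every sequence in $\mathcal S$ with $L_n\to\infty$ has the pair of limits $(Q,0)$. The claim then gives uniqueness for large $L$. This completes the proof of Theorem 2. ∎
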